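\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}\newcommand{\bE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathscr Y}\newcommand{\cN}{\mathscr N}
\newcommand{\cA}{\mathscr A}\newcommand{\cT}{\mathscr T}\newcommand{\cU}{\mathscr U}
\newcommand{\cC}{\mathscr C}\newcommand{\cR}{\mathscr R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}
\newcommand{\nr}{\mathrm{nr}}\newcommand{\sm}{\smallsetminus}
\newcommand{\bigfree}{\mathop{\mbox{\Large$\ast$}}}
\DeclareMathOperator{\Gal}{G}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
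\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Unramified Skolem problems over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any set of primes of positive density in a number field $K$. We prove that every smooth surjective scheme over $\cO_{K,S}$ with geometrically irreducible generic fibre has a section over a finite \'etale covering, with prescribed behaviour at finitely many primes. Thus in the theorem of Rumely and Moret-Bailly all ramification can be confined to $S$. It follows that the maximal extension $K_S$ unramified outside $S$ satisfies a Hasse principle for all smooth varieties, and that Riemann's existence theorem holds in its full non-abelian form: the absolute Galois group of $K_S$ is a free profinite product of inertia groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
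\tableofcontents

\section{Introduction}

The purpose of this article is to show that a set of primes of positive density, however small, leaves enough room for ramification to solve every locally solvable Diophantine problem. Ivanov \cite{Iv1} showed that the Grunwald--Wang theorem, Riemann's existence theorem and the $\mathrm K(\pi,1)$-property extend from sets of density one to \emph{stable} sets $S$, whose density stays bounded below in the tower $K_S/K$. These theorems concern abelian coefficients and pro-$p$ extensions, and each needs a stability hypothesis at $p$. We prove a local-global principle for arbitrary varieties, which yields non-abelian versions of them and needs no stability.

We say that $S$ has \emph{positive upper density} if
\[ \limsup_{x\to\infty}\ \frac{\log x}{x}\,\sharp\{\fp\in S: \mathrm N\fp\le x\}>0 . \]
This holds for every set of positive Dirichlet density, and hence for every stable set. Here is the main result.

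\begin{thm}\label{thm:main}
Let $K$ be a number field, $S\supseteq S_\infty$ a set of primes of positive upper density and $R\subseteq S$ a finite subset. Let $\cY\to\Spec\cO_{K,S}$ be smooth, surjective, separated and of finite type, with geometrically irreducible generic fibre $Y$. For $v\in R$ let $E_v/K_v$ be a finite Galois extension and $\Omega_v\subseteq Y(E_v)$ a non-empty open Galois-stable subset.

Then there are a finite extension $L/K$ \emph{unramified outside $S$} and a point $y\in\cY(\cO_{L,S})$ such that, for $v\in R$, every $K$-embedding $L\to\overline K_v$ has image in $E_v$ and sends $y$ into $\Omega_v$.
\end{thm}

Without the words ``unramified outside $S$'' this is the theorem of Rumely \cite{Ru} and Moret-Bailly \cite{MB}, which controls the ramification of $L$ at only finitely many primes. Tamagawa \cite{Ta} proved an unramified version in positive characteristic, using polynomials that exist only there. We know of no earlier version over number fields. For example, Theorem \ref{thm:main} shows that a smooth projective geometrically connected curve over $\bQ$, with a real point and with points over $\bQ_p^{\nr}$ for all $p$, has points over totally real fields ramified only in any given set of positive density. Some hypothesis on $S$ is needed: by Minkowski's theorem the statement fails for $K=\bQ$, $S=S_\infty$ and $\cY=\bP^1\sm\{0,1,\infty\}$. Finite sets $S$ are not treated here.

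Let $K_S^R$ be the maximal extension of $K$ unramified outside $S$ and completely split in $R$.

\begin{thm}\label{thm:appl}
Let $K,S,R$ be as in Theorem \ref{thm:main} and put $F=K_S^R$.
\begin{itemize}
\item[(A)] \emph{(Local extensions)} $F_v=\overline K_v$ for $v\in S\sm R$, and $F_v=K_v^{\nr}$ for $v\notin S$.
\item[(B)] \emph{(Hasse principle)} If a smooth geometrically irreducible variety over $F$ has points over $F_\fP$ for all primes $\fP$ of $F$, then its $F$-points are Zariski dense. In particular $F$ is an ample field.
\item[(C)] \emph{(Riemann's existence theorem)} There is an isomorphism
\[ \bigfree_{\fP\in R(F)}\mathscr G_\fP\ \ast\bigfree_{\fP\notin S(F)}\mathscr I_\fP\ \stackrel{\sim}{\longrightarrow}\ \Gal_{\overline K/F} \]
from the free \emph{profinite} product of the local absolute Galois groups over $R$ and the inertia groups outside $S$. On each factor it is the embedding given by some extension of $\fP$ to $\overline K$.
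\item[(D)] \emph{($\mathrm K(\pi,1)$-property)} $\Spec\cO_{K,S}$ is a $\mathrm K(\pi,1)$.
\end{itemize}
\end{thm}

For sharply $p$-stable sets, \cite{Iv1} proves the pro-$p$ parts of (A) and (C) and the $p$-part of (D). See \cite[Chapter X]{NSW} for the classical cases, and \cite{Iv2} for more on (A). When $S$ consists of all primes, (C) is Pop's theorem on totally $R$-adic numbers \cite{Po}; see also \cite{HJP}.

The proof has a geometric and an analytic half. First we show that every curve maps to $\bP^1$ with only $K$-rational branch points, in such a way that at all primes but one some fibre satisfies the local condition. We lower the degrees of the branch points step by step, as Belyi \cite{Be} does. His maps destroy the local conditions, so we use maps $m/f^2$ with prescribed critical points, which are reminiscent of Mestre's pencils \cite{Me}. Then we find a rational point of $\bP^1$ that meets the branch points only at primes of $S$ and at finitely many controlled primes. The use of linear equations in primes for fibrations with rational bad fibres goes back to \cite{HSW}; see \cite{LM} for Frobenian sets over $\bQ$. We rely on Kai's theorem \cite{Ka} over number fields. An arbitrary set $S$ may correlate with nilsequences, and we remove this obstruction by dilating the linear forms by generic $S$-units. The idea that dilations decorrelate nilsequences is familiar from \cite{FH}.

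\subsection*{Outline of the article}
Section \ref{sec:prelim} introduces Skolem data. Section \ref{sec:patterns} contains the analytic half and Section \ref{sec:covers} the geometric half; they are independent of each other. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:appl} in Section \ref{sec:appl}.

\subsection*{Notation}
We mostly follow \cite{NSW}. Primes may be archimedean, and $S_\infty$ is the set of archimedean ones. We put $n=[K:\bQ]$ and $K_\bR=K\otimes\bR$, and $C_K$ is the id\`ele class group. The valuation rings of $K_v$ and $K_v^{\nr}$ are $\cO_v$ and $\cO_v^{\nr}$. The completion of an infinite extension means the union of the completions of its finite subextensions. The symbol $\bE$ denotes an average. Throughout, $S\supseteq S_\infty$ has positive upper density.

\section{Sets of positive density and Skolem data}\label{sec:prelim}

\subsection{Warm-up: the subgroup $H_S$}

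\begin{lm}\label{lm:HS}
Only finitely many unitary characters of $C_K$ are trivial on $K_v^*$ for almost all $v\in S$.
\end{lm}

\begin{proof}
Let $\chi_1,\dots,\chi_m$ be distinct such characters. A quotient $\chi_i/\chi_j$ with $i\ne j$ is not a power of the norm, since $\mathrm N\fp^{\sqrt{-1}\tau}=1$ for two different residue characteristics forces $\tau=0$. By Hecke's prime number theorem,
\[ m^2\,\sharp\{\fp\in S:\mathrm N\fp\le x\}-O(1)\le\sum_{\mathrm N\fp\le x}\Bigl|\sum_i\chi_i(\fp)\Bigr|^2=(m+o(1))\frac{x}{\log x}. \]
So $m$ is bounded.
\end{proof}

These characters form a finite group. Their common kernel $H_S\subseteq C_K$ is therefore open and of finite index. We say that an id\`ele lies in $H_S$ if its class does.

\begin{lm}\label{lm:monoid}
Let $T$ be a finite set of primes and $\cU$ a neighbourhood of $1$ in the id\`ele group. There is a finite set $S_1\subseteq S\sm T$ of finite primes with the following property. For every id\`ele $h\in H_S$ of sufficiently large norm there is $\mu\in\prod_{v\in S_1}(\cO_v\sm\{0\})$ such that $h\mu\,\cU$ meets $K^*$.
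\end{lm}

\begin{proof}
We may take $\cU$ open and relatively compact. The finite primes $v\in S\sm T$ with $K_v^*\subseteq H_S$ form a cofinite subset $S'$ of $S$. By duality, $\Delta=\bigoplus_{v\in S'}K_v^*$ has dense image in $H_S$. Let $\varpi\in\Delta$ be a uniformizer at one prime. As $H_S/\varpi^\bZ$ is compact, $H_S\subseteq\varpi^\bZ\Phi\,\cU$ in $C_K$ for a finite set $\Phi\subset\Delta$. This remains true if we multiply $\Phi$ by a common denominator, so we may assume that $\Phi$ is integral. Write $h^{-1}=\varpi^j\phi u$ in $C_K$. If the norm of $h$ is large then $j\ge0$, and we take $\mu=\varpi^j\phi$.
\end{proof}

\subsection{Key definitions}

\begin{Def}
Let $Y$ be a smooth geometrically irreducible variety over $K$. A \textbf{Skolem datum} on $Y$ gives, for every prime $v$, a Galois extension $E_v/K_v$ and a non-empty open Galois-stable set $\Omega_v\subseteq Y(E_v)$. We require that for some finite $T\supseteq S_\infty$ and some smooth surjective separated model $\cY$ of finite type over $\cO_{K,T}$,
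\begin{equation}\label{eq:standard}
E_v=K_v^{\nr}\quad\text{and}\quad\Omega_v=\cY(\cO_v^{\nr})\qquad\text{for } v\notin T .
\end{equation}
A finite reduced subscheme of $Y$ is \textbf{admissible at $v$} if all its $\overline K_v$-points lie in $\Omega_v$.
\end{Def}

\begin{thm}\label{thm:skolem}
For every Skolem datum on $Y$ and every finite set $R$ of primes, some closed point of $Y$ is admissible at all $v\notin S$ and at all $v\in R$.
\end{thm}

This implies Theorem \ref{thm:main}: spread $\cY$ out over $\cO_{K,T}$ with $R\subseteq T\subseteq S$ finite, and choose the datum arbitrarily on $T\sm R$. Each $\Omega_v$ is Zariski dense, so a Skolem datum can be shrunk to one on any dense open subset of $Y$.

We use Moret-Bailly's theorem in the following form. (At $v\in T$ one first replaces $E_v$ by a finite Galois subextension over which $\Omega_v$ has a point.)

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{MB}}]\label{thm:MB}
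Let $T$ and $\cY$ be as in \eqref{eq:standard}, and let $v_0\in T$. There is a closed point $D\in Y$, admissible at all $v\in T\sm\{v_0\}$, whose closure in $\cY$ is finite over $\cO_{K,T}$.
\end{thm}

Such a point is also admissible at every $v\notin T$ that is unramified in its residue field.

\section{Linear patterns of $S$-units}\label{sec:patterns}

\subsection{Key result}

\begin{thm}\label{thm:units}
Let $k\ge3$ and let $e_1,\dots,e_{k-1}\in K$ be distinct. Let $(t_v)$ be an ad\`ele such that each $(t_v-e_i)_v$ is an id\`ele in $H_S$. Let $T\supseteq S_\infty$ be a finite set outside which the $e_i$ are integral and all $t_v-e_i$ and $e_i-e_j$ $(i\ne j)$ are units. Then there is $t\in K$, arbitrarily close to $t_v$ for $v\in T$, such that all $t-e_i$ lie in $\cO_{K,S\cup T}^*$.
\end{thm}

We will deduce this from Proposition \ref{prop:generic}, which finds sufficiently generic linear patterns in any dense set of prime elements.

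Fix a fractional ideal $\fa$ and a $\bZ$-basis of it. Cubes in $K_\bR$ refer to this basis. Fix a cube $Q_0$ with closure in $K_\bR^*$, a sequence of real numbers $N\to\infty$ and a non-principal ultrafilter on this sequence. Limits, $O(\cdot)$ and the phrase ``almost all $N$'' refer to the ultrafilter. For a $K$-subspace $V\subseteq K^t$ put $V_\fa=V\cap\fa^t$. We call $V$ \emph{non-degenerate} if the coordinates are non-zero and pairwise non-proportional on $V$.

\subsection{Nilsequences}

A \emph{nilsequence} is a family of functions $x\mapsto F(g_N(x)\Gamma)$ on $\fa$, indexed by $N$. Here $G$ is a connected, simply connected nilpotent Lie group with a lattice $\Gamma$, the function $F\colon G/\Gamma\to\bR$ is continuous, and $g_N\colon K_\bR\to G$ is polynomial in exponential coordinates, of degree bounded independently of $N$. Such maps are polynomial in the sense of \cite{GT2} for the filtration obtained by repeating each term of the lower central series boundedly often. The set $\cN$ of nilsequences contains the periodic functions. Any continuous function of finitely many members of $\cN$ is again in $\cN$.

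A family of real polynomials of bounded degree is \emph{major} if there is an integer $q\ge1$ such that each coefficient $\alpha$ in degree $j\ge1$ satisfies $\|q\alpha\|_{\bR/\bZ}=O(N^{-j})$. Major polynomials form a $\bQ$-vector space. Expanding shows that this space is stable under substitutions $y\mapsto Ay+y_N$, where $A$ is a fixed rational matrix and $y_N=O(N)$ is rational with bounded denominator. A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\bR$ with $\eta(\Gamma)\subseteq\bZ$. We call a nilsequence \emph{irrational} if $\eta\circ g_N$ is not major for any horizontal $\eta\ne0$.

\begin{thm}[Green--Tao]\label{thm:leibman}
Given $G/\Gamma$, $F$, a degree bound, $d\ge1$ and $\epsilon>0$, there is a finite set $\Xi$ of non-zero horizontal characters with the following property. Let $g_N\colon\bR^d\to G$ be polynomial maps obeying the degree bound, such that no $\eta\circ g_N$ with $\eta\in\Xi$ is major. Then for every coset $\mathscr L$ of a finite index subgroup of $\bZ^d$ and every convex body $\cR$ with non-empty interior,
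\[ \Bigl|\lim\bE_{y\in\mathscr L\cap N\cR}F(g_N(y)\Gamma)-\int_{G/\Gamma}F\Bigr|\le\epsilon . \]
\end{thm}

For cubes in $\bZ^d$ of side proportional to $N$ this is \cite[Theorem 8.6]{GT2}, as corrected in the erratum. The general case follows by tiling $\mathscr L\cap N\cR$, up to an arbitrarily small proportion, with boundedly many such cubes in a basis of the lattice, and using the affine invariance above.

\begin{lm}\label{lm:cells}
Let $\theta\in\cN$ take values in $[0,1]$ and let $\epsilon>0$. There are an integer $q\ge1$ and a partition of $Q_0$ into congruent cubes $Q$ such that, on each \emph{cell} $(\beta+q\fa)\cap NQ$ and for almost all $N$, the function $\theta$ is within $\epsilon$ of an irrational nilsequence whose $F$ takes values in $[0,1]$.
\end{lm}

\begin{proof}
Truncating $F$, we may assume $0\le F\le1$. We use induction on $\dim G$. Suppose $\eta\circ g_N$ is major for some $\eta\ne0$. We may assume $\eta(a)=1$ for some $a\in\Gamma$. Let $q$ be as in the definition of major, and fix a class $\beta+q\fa$. Then $\eta\circ g_N=\sigma_N+\rho_N$, where the polynomial $\rho_N$ is integer-valued on this class and the coefficients of $\sigma_N$ in degree $j\ge0$ are $O(N^{-j})$. The polynomial map $g_N'=a^{-\sigma_N}g_Na^{-\rho_N}$ takes values in $G'=\ker\eta$, in which $\Gamma\cap G'$ is a lattice. On the class we have $g_N(x)\Gamma=a^{\sigma_N(x)}g'_N(x)\Gamma$. If the cube $Q$ is small, then on $NQ$ the function $\sigma_N$ is close to a constant $\sigma$ independent of $N$. There $\theta$ is within $\epsilon/2$ of $F(a^\sigma g_N'(x)\Gamma)$, which is a nilsequence on $G'$. Apply the induction hypothesis to these finitely many nilsequences and take a common refinement.
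\end{proof}

\subsection{Transference}

Call $x\in\fa$ \emph{prime} if $x\fa^{-1}$ is a prime ideal. For such $x$ put $\Lambda(x)=\operatorname{res}_{s=1}\zeta_K(s)\cdot\log\mathrm N(x\fa^{-1})$, and put $\Lambda(x)=0$ otherwise. Let $\varphi(W)=\sharp(\cO_K/W)^*$. We quote three theorems.

\smallskip\noindent\textbf{(K)} \emph{Linear patterns of primes} (the main theorem of \cite{Ka}, in its form for a fractional ideal). Let $\psi_1,\dots,\psi_t\colon\bZ^d\to\fa$ be affine maps. Assume that each linear part, and each pair of linear parts viewed as a map to $\fa^2$, has finite cokernel. Then, uniformly for convex $\Omega\subseteq[-N,N]^d$,
\[ \sum_{y\in\Omega\cap\bZ^d}\prod_i\Lambda(\psi_i(y))=\vol(\Omega)\prod_p\beta_p+o(N^d). \]
Here $\beta_p$ is $(p^n/\varphi(p))^t$ times the probability that every $\psi_i(y)$ generates $\fa/p\fa$.

\smallskip\noindent\textbf{(I)} \emph{Relative inverse theorem} (\cite[Theorem 5.1]{DK}, based on \cite{GTZ}). Given $s\ge2$, $C\ge20$ and $\delta>0$, there are $\eta,c>0$, a nilmanifold $G/\Gamma$ and a Lipschitz bound such that the following holds. Let $X'\in[CX,2CX]$ be prime, and let $\nu\ge0$ satisfy $\|\nu-1\|_{U^{2s}(\bZ/X')}\le\eta$. If $f$ is real on $[1,X]$ with $|f|\le\nu$ and $\|f\|_{U^s[X]}\ge\delta$, then $|\bE_{j\le X}f(j)F(a^jx)|\ge c$ for some $a\in G$, $x\in G/\Gamma$ and some $F$ with $|F|\le1$ obeying the Lipschitz bound.

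\smallskip\noindent\textbf{(C)} \emph{Relative counting lemma} \cite[Theorem 2.17]{CFZ}. Given $k$ and $\gamma>0$, there is $\eta>0$ such that the following holds. Let $Z$ be a finite set. For $1\le i\le k$ let $0\le g_i\le\nu_i$ and $0\le\tilde g_i\le1$ be functions on $Z^k$ that do not depend on the $i$-th variable. Assume that every subproduct of $\prod_i\prod_{\omega\in\{0,1\}^{[k]\sm\{i\}}}\nu_i(z^{(\omega)})$ has average within $\eta$ of $1$, over $z^{(0)},z^{(1)}\in Z^k$. Assume also that $|\bE(g_i-\tilde g_i)\prod_{j\ne i}1_{B_j}|\le\eta$ whenever each $1_{B_j}$ is independent of the $i$-th and $j$-th variables. Then $|\bE\prod_ig_i-\bE\prod_i\tilde g_i|\le\gamma$.

\smallskip
Let $W$ be an integer, independent of $N$, divisible by all primes up to $w$. Put $M=N/W$. Call $b\in\fa$ \emph{reduced} if it generates $\fa/W\fa$, and in that case put
\[ \nu_b(y)=\frac{\varphi(W)}{W^n}\Lambda(b+Wy),\qquad D_b=\{y\in\fa: b+Wy\in NQ_0\}. \]
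For a family of finitely supported real functions $f$ on $\fa$, define the Gowers norm by
\[ \|f\|_{U^s}^{2^s}=\lim M^{-n(s+1)}\sum_{y\in\fa,\ h\in\fa^s}\ \prod_{\omega\in\{0,1\}^s}f(y+\omega\cdot h). \]
If $V\subseteq K^t$ is non-degenerate and $b_1,\dots,b_t$ are reduced, then
\begin{equation}\label{eq:lf}
\lim M^{-n\dim V}\sum_{y\in V_\fa}\prod_i\bigl((\nu_{b_i}-1)1_{D_{b_i}}\bigr)(y_i)=O_V(1/w).
\end{equation}
Indeed, expand the product and apply (K) to each term. The factors $\beta_p$ with $p\mid W$ cancel the normalization. For the other $p$, pairwise independence modulo $p$ gives $\beta_p=1+O(p^{-2})$. So every term is the same volume times $\pm(1+O(1/w))$, and the signs cancel. In particular $\|(\nu_b-1)1_{D_b}\|_{U^s}\to0$ as $w\to\infty$, uniformly in $W$ and $b$.

\begin{lm}\label{lm:transfer}
The following statements hold uniformly in $W$ and in the reduced elements $b,b_i$, once $w$ is large enough in terms of the given data.
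\begin{itemize}
\item[(a)] Given $G/\Gamma$, a degree bound, a compact set of functions $F$ and $\epsilon>0$, all nilsequences $\phi$ built from these data satisfy $|\lim\bE_{D_b}(\nu_b-1)\phi|\le\epsilon$.
\item[(b)] Given $s\ge2$ and $\eta>0$, there are $c>0$ and data $G/\Gamma$, degree bound and compact set as in (a) such that the following holds. If $f$ is supported on $D_b$, $|f|\le\nu_b+1$ and $\|f\|_{U^s}>\eta$, then $\lim\bE_{D_b}f\phi\ge c$ for a nilsequence $\phi$ built from these data with $|\phi|\le1$.
\item[(c)] Given a non-degenerate plane $V\subset K^k$ with $k\ge3$, and $\gamma>0$, there is $\eta>0$ such that the following holds. If $0\le g_i\le\nu_{b_i}$ and $0\le\tilde g_i\le1$ are supported on $D_{b_i}$ and $\|g_i-\tilde g_i\|_{U^{k-1}}\le\eta$, then
\[ \lim M^{-2n}\Bigl|\sum_{y\in V_\fa}\Bigl(\prod_ig_i(y_i)-\prod_i\tilde g_i(y_i)\Bigr)\Bigr|\le\gamma . \]
\end{itemize}
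\end{lm}

\begin{proof}
(a) We follow \cite[\S11]{GT1}. By compactness it suffices to treat one $F$. Let $s$ be the degree of the filtration. The point $g_N(y)\Gamma$ is a continuous function of the points $g_N(y+\omega\cdot h)\Gamma$ with $0\ne\omega\in\{0,1\}^{s+1}$. This function is defined on a compact set and does not depend on $g_N,y,h$ (the parallelepiped constraint, see \cite[Appendix A]{GMV}). By the Stone--Weierstrass theorem, $\phi(y)$ is within $\epsilon/4$ of a fixed finite sum of products $\prod_{\omega\ne0}F_\omega(g_N(y+\omega\cdot h)\Gamma)$. Put $f=(\nu_b-1)1_{D_b}$, multiply by $f(y)$, and average over $y\in D_b$ and over those $h$ with all $y+h_j\in D_b$. All points $y+\omega\cdot h$ then lie in a box of side $O(M)$. The Gowers--Cauchy--Schwarz inequality gives $|\lim\bE_{D_b}f\phi|\le\epsilon/2+O(\|f\|_{U^{s+1}})$.

(b) Translate $D_b$ and embed it in $[1,X]$ by $y\mapsto\sum_jy_jB^{j-1}$, where $B$ is a large constant multiple of $M$ and $X=B^n$. This map is a Freiman isomorphism onto its image, so it changes Gowers norms by bounded factors. Apply (I) to $f/2$ with the majorant $1+\frac12(\nu_b-1)1_{D_b}$. The functions $F$ obtained for varying $N$ converge uniformly along the ultrafilter, by the Arzel\`a--Ascoli theorem.

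(c) Let $p\in[CM,2CM]$ be prime and $Z=\fa/p\fa$. Choose non-zero $u^{(j)}\in V\cap\cO_K^k$ with $j$-th coordinate zero. The other coordinates of $u^{(j)}$ are non-zero. The map $z\mapsto\sum_jz_ju^{(j)}$ sends $Z^k$ onto $V_\fa/pV_\fa$, and its $i$-th coordinate $L_i(z)$ involves exactly the $z_j$ with $j\ne i$. Apply (C) to $g_i\circ L_i$, $\tilde g_i\circ L_i$ and the majorants $(1+(\nu_{b_i}-1)1_{D_{b_i}})\circ L_i$.

The forms $L_i(z^{(\omega)})$ involve different sets of variables, so any subfamily of them parametrizes a non-degenerate subspace. If $C$ is large in terms of $V$, a tuple of points of the sets $D_{b_i}$ that lies in one of these subspaces, or in $V$, modulo $p$ lies in it exactly. Hence the first hypothesis of (C) follows from \eqref{eq:lf}. The second follows from the Cauchy--Schwarz inequality, which bounds the average in question by the $U^{k-1}(Z)$-norm of $g_i-\tilde g_i$. Finally, the averages in the conclusion of (C) are $p^{-2n}$ times the sums over $V_\fa$.
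\end{proof}

\subsection{Generic patterns}

\begin{prop}\label{prop:generic}
Let $k\ge3$ and $\alpha>0$. Let $\cA=\cA_N\subseteq\fa\cap NQ_0$ be sets of prime elements with $\lim\bE_{\fa\cap NQ_0}\Lambda1_\cA\ge\alpha$. Then there are an integer $q\ge1$, a neighbourhood $\cU_\infty$ of $1$ in $K_\bR^*$, and finitely many non-zero tuples $(P_1,\dots,P_k)$ of rational forms on $K\cong\bQ^n$, each tuple having a common positive degree, with the following property. A non-degenerate plane $V\subset K^k$ meets $\cA_N^k$ for almost all $N$, provided that
\begin{itemize}
\item[(i)] for every finite $v$, the space $V\otimes_KK_v$ contains a vector of units, all congruent to $1$ modulo $q$;
\item[(ii)] $V_\bR=V\otimes\bR$ meets $\cU_\infty^k$;
\item[(iii)] for each of the tuples, $\sum_iP_i(x_i)$ does not vanish identically on $V$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\epsilon>0$ so small that $3k\sqrt\epsilon<\alpha/8$ and $(k+1)\epsilon+8^nk\sqrt\epsilon<\frac12(\alpha/2)^k$.

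\emph{Step 1: the data.} Give bounded families of functions the semidefinite scalar product $\langle f,f'\rangle=\lim\bE_{\fa\cap NQ_0}\Lambda ff'$, and pass to the associated Hilbert space. Let $h$ be the projection of $1_\cA$ to the closure of $\cN$. Truncation to $[0,1]$ does not increase the distance to $1_\cA$. By Pythagoras, $h$ is therefore a limit of nilsequences with values in $[0,1]$. Choose one, $\theta$, with $\|h-\theta\|\le\epsilon$.

Lemma \ref{lm:cells} gives $q$, cubes $Q$, and on each cell an irrational approximation $F(g_N(x)\Gamma)$ to $\theta$. Let $\mu=\int F$ be its mean. Write $\frac12Q$ for the concentric cube of half the side. Choose $\cU_\infty$ so small that $uu'^{-1}\cdot\frac12Q$ lies in the interior of $Q$ for all $Q$ and all $u,u'\in\cU_\infty$.

For each cell, apply Theorem \ref{thm:leibman} to $F^{\otimes k}$ on $(G/\Gamma)^k$, with $d=2n$ and $\epsilon$. Let $(\eta_1,\dots,\eta_k)\in\Xi$. By irrationality there is $j\ge1$ such that the degree $j$ part of some $\eta_i\circ g_N$ is not major. Consider the $\bQ$-vector space of real sequences modulo those allowed as coefficients of a major form of degree $j$. Applying a suitable $\bQ$-linear functional on this space to the coefficients of the degree $j$ parts of the $\eta_i\circ g_N$, we obtain rational forms $P_i$, not all zero. These are our tuples. If $\sum_i\eta_i(g_N(x_i))$ is major on $V$, then $\sum_iP_i(x_i)$ vanishes on $V$.

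Now fix $V$ satisfying (i)--(iii). We have shown that, for every cell,
\begin{equation}\label{eq:indep}
\lim\bE_{x\in\mathscr L\cap N\cR}\prod_iF(g_N(x_i)\Gamma)\ge\mu^k-\epsilon
\end{equation}
for all cosets $\mathscr L$ of finite index subgroups of $V_\fa$ and all convex bodies $\cR\subset V_\bR$ with non-empty interior.

\emph{Step 2: a finer model.} By (ii), each $\cR_Q=V_\bR\cap Q^k$ has non-empty interior. Normalize volume so that $V_\fa$ has covolume $1$, and put $\gamma=\frac14(\alpha/2)^k\min_Q\vol\cR_Q$. Take $\eta$ from Lemma \ref{lm:transfer}(c), and then $c$ from Lemma \ref{lm:transfer}(b) with $s=k-1$. Choose $\theta'\in\cN$ with values in $[0,1]$ and $\|h-\theta'\|\le\epsilon'=\min(\epsilon,c\alpha/16k)$. Finally let $W$ be divisible by $q$, with $w$ large. Call a reduced class $b$ modulo $W$ \emph{bad} if
\[ f_b(y)=\bigl(\nu_b(y)1_\cA(b+Wy)-\theta'(b+Wy)\bigr)1_{D_b}(y) \]
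satisfies $\|f_b\|_{U^{k-1}}>\eta$.

We claim that the proportion of bad classes is at most $2\epsilon'/c$. For bad $b$, Lemma \ref{lm:transfer}(b) gives $\phi_b$ with $\lim\bE_{D_b}f_b\phi_b\ge c$. Part (a), applied to $\theta'(b+Wy)\phi_b(y)$, then gives
\[ \lim\bE_{y\in D_b}\,\nu_b(y)\,(1_\cA-\theta')(b+Wy)\,\phi_b(y)\ge c/2 . \]
Define $\phi\in\cN$ by $\phi(b+Wy)=\phi_b(y)$ on the bad classes and $\phi=0$ elsewhere. Then $\langle1_\cA-\theta',\phi\rangle$ is at least $c/2$ times the proportion of bad classes. It also equals $\langle h-\theta',\phi\rangle\le\epsilon'$. This proves the claim.

\emph{Step 3: choice of a cell.} By (i) and the Chinese remainder theorem, there is $u\in V\cap\cO_K^k$ whose coordinates are prime to $W$ and congruent to $1$ modulo $q$. Choose a reduced class $b$ and a cube $Q$ uniformly at random. Each $bu_i$ is then a uniformly distributed reduced class. Let $\mu(b,Q)$ be the mean attached to the cell $(b+q\fa)\cap NQ$, and put
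\[ \Delta(b,Q)=\lim\bE_{(b+W\fa)\cap NQ}|\theta-\theta'| . \]
We have $\langle\theta,1\rangle\ge\alpha-\epsilon$ and $\langle|\theta-\theta'|,1\rangle\le2\epsilon$. By Lemma \ref{lm:transfer}(a), and Theorem \ref{thm:leibman} for the irrational approximations, the expectation of $\mu(b,Q)$ is at least $\alpha-3\epsilon$, and that of $\Delta(b,Q)$ is at most $3\epsilon$. So $\mu(b,Q)\ge\alpha/2$ with probability greater than $\alpha/4$. The probability that some $bu_i$ is bad or has $\Delta(bu_i,Q)>\sqrt\epsilon$ is at most $2k\epsilon'/c+3k\sqrt\epsilon<\alpha/4$. Fix $(b,Q)$ such that $\mu(b,Q)\ge\alpha/2$, no $bu_i$ is bad, and all $\Delta(bu_i,Q)\le\sqrt\epsilon$.

\emph{Step 4: counting.} Put $\mathscr P=(bu+WV_\fa)\cap N\cR_Q$. All coordinates of its points lie in the one cell $(b+q\fa)\cap NQ$. So \eqref{eq:indep} gives
\[ \lim\bE_{x\in\mathscr P}\prod_i\theta(x_i)\ge(\alpha/2)^k-(k+1)\epsilon . \]
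To replace $\theta$ by $\theta'$ we bound the distribution of $x_i$. The $i$-th projection $V_\fa\to\fa$ is surjective, since it is so locally by (i). By (ii), the $i$-th projection of $\cR_Q$ contains $\frac12Q$. Taking midpoints between $\cR_Q$ and a largest fibre of this projection shows that $\vol\cR_Q$ is at least $8^{-n}\vol Q$ times the volume of that fibre. Hence the distribution of $x_i$ is at most $8^n+o(1)$ times the uniform distribution on $(bu_i+W\fa)\cap NQ$. The replacement therefore costs at most $8^nk\sqrt\epsilon$, and
\[ \lim M^{-2n}\sum_{x\in\mathscr P}\prod_i\theta'(x_i)\ge\tfrac12(\alpha/2)^k\vol\cR_Q\ge2\gamma . \]
Apply Lemma \ref{lm:transfer}(c) with $b_i=bu_i$, $g_i(y)=\nu_{b_i}(y)1_\cA(b_i+Wy)$ and $\tilde g_i(y)=\theta'(b_i+Wy)1_{D_{b_i}}(y)$. It shows that $\sum_{y\in V_\fa}\prod_ig_i(y_i)>0$ for almost all $N$. So $bu+Wy\in V\cap\cA^k$ for some $y$.
\end{proof}

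\subsection{Proof of Theorem \ref{thm:units}}

There is $C$ such that, for arbitrarily large $N$, the set $S$ contains $\gg N^n/\log N$ primes with norm in $[N^n/C,N^n]$. By the pigeonhole principle we may assume that they lie in one ideal class, so that they have the form $x\fa^{-1}$. By the unit theorem we may choose the $x/N$ in a fixed compact subset of $K_\bR^*$. Using the pigeonhole principle again, we confine the $x/N$ to one small cube $Q_0$, and the $x$ to one class modulo a high power of the primes in $T$. We obtain sets $\cA_N$ as in Proposition \ref{prop:generic}. The ratio of any two elements of $\cA_N$ is an $S$-unit, as close to $1$ at the primes of $T$ as we wish. Let $q$, $\cU_\infty$ and the tuples be given by the proposition, and let $T'$ be the union of $T$ with the primes dividing $q$.

On $K^2$ consider the forms $\ell_i(\xi,\zeta)=\xi-e_i\zeta$ for $i<k$ and $\ell_k(\xi,\zeta)=\zeta$. Let $\omega$ be the adelic vector $(t_v,1)_v$. All $\ell_i(\omega)$ are id\`eles in $H_S$. For $\gamma\in(K_\bR^*)^k$, consider the condition that $\sum_iP_i(\ell_i(\cdot)/\gamma_i)$ is non-zero on $K_\bR^2$ for each of our tuples. It is open, and invariant under multiplying $\gamma$ by a positive real number. It holds for $\gamma_i=\rho_i\ell_i(\omega_\infty)$ with generic positive reals $\rho_i$, because the $i$-th summand scales by a negative power of $\rho_i$. Fix such $\rho_i$ very close to $1$.

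For $\lambda>0$, multiplying the archimedean components of $\ell_i(\omega)$ by $\lambda\rho_i$ gives an id\`ele in $H_S$. Apply Lemma \ref{lm:monoid} $k$ times to obtain pairwise disjoint finite sets $S_i\subseteq S\sm T'$, and then take $\lambda$ large. We get $c_1,\dots,c_k\in K^*$ such that:
\begin{itemize}
\item[-] $c_i/\ell_i(\omega_v)$ is very close to $1$ at each finite $v\in T'$;
\item[-] $c_i/\lambda\rho_i\ell_i(\omega_\infty)$ is very close to $1$ in $K_\bR$;
\item[-] $c_i$ is integral at the primes of $S_i$ and a unit outside $T'\cup S_i$.
\end{itemize}
Let $V$ be the image of $(\ell_i/c_i)_i\colon K^2\to K^k$. It is a non-degenerate plane and satisfies (iii). The image of $\lambda\omega_\infty$ verifies (ii). The image of $\omega_v$ verifies (i) for $v\notin\bigcup S_i$. For $v\in S_i$, take a primitive vector in $\cO_v^2$ on which $\ell_i$ has the value $c_i$ and the other forms have unit values. If $c_i$ is a unit, a multiple of $\omega_v$ will do. Otherwise any primitive vector with $\ell_i=c_i$ will do, because the forms are pairwise independent modulo $v$.

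So there is $(\xi,\zeta)\in K^2$ with $x_i=\ell_i(\xi,\zeta)/c_i\in\cA_N$ for all $i$. For $t=\xi/\zeta$ we have
\[ t-e_i=\frac{c_i}{c_k}\cdot\frac{x_i}{x_k}. \]
This is a unit outside $S\cup T$, and it is close to $t_v-e_i$ for $v\in T$. \qed

\section{Coverings of the line with rational branch points}\label{sec:covers}

In this section $U$ is a smooth geometrically irreducible affine curve with a Skolem datum, $C$ is its smooth completion, and $Z=C\sm U$. We fix one finite prime $v_0$, at which nothing will be required.

\subsection{Good maps}

For a finite map $\psi\colon C\to\bP^1_K$, let $\Omega_v(\psi)$ be the set of $t\in\bP^1(K_v)$ whose fibre consists of $\deg\psi$ distinct points of $\Omega_v$. It is open, by the implicit function theorem.

\begin{Def}
The map $\psi$ is \textbf{good} if
\begin{itemize}
\item[(G1)] $\psi(Z)$ is a single rational point $P_\psi$;
\item[(G2)] all ramification indices over points other than $P_\psi$ are at most $2$;
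\item[(G3)] $\Omega_v(\psi)\ne\emptyset$ for all $v\ne v_0$.
\end{itemize}
We write $B_\psi$ for the set of closed points consisting of $P_\psi$ and the branch points.
\end{Def}

\begin{thm}\label{thm:belyi}
There is a good map $\psi$ with $B_\psi\subseteq\bP^1(K)$.
\end{thm}

The theorem follows by induction from Propositions \ref{prop:first} and \ref{prop:lower} below. Two points of $\bP^1(K_v^{\nr})$ \emph{meet} if they have the same reduction. The next lemma is a special case of Beckmann's theorem \cite{Bk}.

\begin{lm}\label{lm:spec}
Let $\psi$ satisfy (G1) and (G2). For almost all $v$ the following holds. If $t\in\bP^1(K_v^{\nr})\sm B_\psi$ does not meet $P_\psi$, and meets the other points of $B_\psi$ only with even multiplicity, then $\psi^{-1}(t)$ consists of $\deg\psi$ distinct points of $\Omega_v$.
\end{lm}

\begin{proof}
For almost all $v$, the map $\psi$ extends to a finite map of smooth proper curves over $\cO_v^{\nr}$, and the preimage of the complement of $P_\psi$ lies in the model of $U$. Moreover $v\nmid2$, the points of $B_\psi$ do not meet, and away from $P_\psi$ the ramification divisor is a disjoint union of sections. \'Etale locally along such a section, $\psi$ is given by $t-\beta=s^2$ with $\beta\in B_\psi$. This equation has two solutions in $\cO_v^{\nr}$ when $v(t-\beta)$ is even. At the remaining points we use Hensel's lemma.
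\end{proof}

\subsection{Existence of a good map}

\begin{prop}\label{prop:first}
Good maps exist.
\end{prop}

\begin{proof}
Let $g$ be the genus of $C$ and $z=\deg Z$. Choose $T\ni v_0$ so large that \eqref{eq:standard} holds with the model $\cC\sm\overline Z$, where $\cC$ is a smooth proper model of $C$, and that the residue fields outside $T$ have more than $8g+8$ elements. Apply Theorem \ref{thm:MB} repeatedly, removing the points already found. We obtain a reduced divisor $D$ of degree $\delta\ge2z+4g+2$, admissible at $T\sm\{v_0\}$, whose closure is disjoint from $\overline Z$.

We take for $\psi$ an element $s$ of $H=\mathrm H^0(C,\cO(D-Z))$. A general $s$ has polar divisor $D$, and it maps $Z$ to $0$. Since $\delta-z\ge2g+2$, the $2$-jet of $s$ at any point outside $D\cup Z$ can be prescribed freely. So a general $s$ also satisfies (G2). The fibre over $\infty$ is $D$. This gives (G3) at all primes except the finitely many $v\notin T$ that ramify in $D$.

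Let $v$ be one of these, with residue field $\mathbb F_q$. On the special fibre, we claim that the section $1+\bar s$ of $\cO(D)$ has reduced divisor for some $\bar s\in\mathrm H^0(\cC_{\mathbb F_q},\cO(D-Z))$. This section does not vanish on $Z$. Consider a closed point outside $Z$ of degree $e\le\delta/2$. By Riemann--Roch, a random $1+\bar s$ has a double zero there with probability at most $q^{-2e}+q^{-(\delta-z+1-2g)}$. There are at most $(2g+2)q^e$ points of degree $e$. So the probability of having some double zero is at most $(2g+2)\cdot4/q<1$, which proves the claim.

The section $\bar s$ lifts to $\cO_v$. For $s\in H$ close to a lift, the fibre over $-1$ is finite \'etale over $\cO_v$ and disjoint from $\overline Z$, so $-1\in\Omega_v(s)$. Weak approximation in $H$ completes the proof.
\end{proof}

\subsection{Lowering the degree of a branch point}

\begin{prop}\label{prop:lower}
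Let $\psi$ be good, and suppose that the largest degree $d$ of a point of $B_\psi$ is at least $2$. There is $\phi\colon\bP^1\to\bP^1$ such that $\phi\psi$ is good, and $B_{\phi\psi}$ has no point of degree greater than $d$ and fewer points of degree $d$ than $B_\psi$.
\end{prop}

\begin{proof}
Let $m\in K[x]$ be the monic polynomial of a point of $B_\psi$ of degree $d$. Choose $T\supseteq S_\infty\cup\{v_0\}$ so large that for $v\notin T$ the following holds: Lemma \ref{lm:spec} applies, $m$ is integral, the geometric points of $B_\psi$ are unramified and do not meet, and the residue characteristic exceeds $5(d+1)+\deg B_\psi$. By strong approximation there are infinitely many $b\in\cO_{K,T}$ lying in $\Omega_v(\psi)$ for all $v\in T\sm\{v_0\}$. Choose one and translate it to $0$. In particular $0\notin B_\psi$.

Put $c=1$ if $d$ is odd and $c=-2$ if $d$ is even. Put $r=(d+c)/2$, so that $0\le r<d$. For a polynomial $f$ of degree at most $r$, let
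\[ \phi=\frac{x^cm}{f^2}=\frac{m_1}{f_1^2},\qquad (m_1,f_1)=\begin{cases}(xm,f)&\text{if $d$ is odd,}\\ (m,xf)&\text{if $d$ is even.}\end{cases} \]
Then $\phi'=x^{c-1}w_f/f^3$, where
\[ w_f=(cm+xm')f-2xmf' . \]
The polynomial $w_f$ is linear in $f$ and has degree at most $d+r-1$.

\emph{Step 1: general $f$.} Let $d\ge3$, so that $r\ge1$. As $m$ is squarefree and $m(0)\ne0$, the linear system of the $w_f$ has no finite base point. It has none at $\infty$, since $w_{x^{r-1}}$ has degree $d+r-1$. By Bertini's theorem, for general $f$ both $f_1$ and $w_f$ are squarefree of maximal degree and have no zero on $B_\psi$. Then $\phi$ has degree $\deg m_1$, is simply ramified, and is unramified on $B_\psi$. If $d=2$, then $\phi$ is a multiple of $m/x^2$. Its critical points are $0$ and the harmonic conjugate of $0$ with respect to the roots of $m$. Both are rational, and they avoid $B_\psi$ for all but finitely many choices of $b$. In either case $\phi\psi$ satisfies (G1) and (G2).

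Now $\phi$ sends the roots of $m$ to $0$ and the roots of $f_1$ to $\infty$. Suppose that $w_f$ has a factor of degree $r$ over $K$. Its cofactor has degree at most $d-1$, so all new branch points have degree less than $d$. It remains to find such an $f$, general in the above sense, for which (G3) holds.

\emph{Step 2: parametrization.} For monic $g$ of degree $r$, the condition $g\mid w_f$ is a system of $r$ linear equations in the $r+1$ coefficients of $f$. Let $f_g$ be the solution given by the maximal minors (so $f_g=1$ if $r=0$). Its coefficients are polynomials over $\cO_{K,T}$ in those of $g$. We have
\[ w_{x^j}=(c-2j)m(0)\,x^j+\text{higher terms},\qquad c-2j\ne0\quad\text{for } j\ge0. \]
So for $g=x^r$ the system has rank $r$, and $f_g$ is a non-zero multiple of $x^r$. Also $w_{x^r}/x^r$ is prime to $x^r$. By the implicit function theorem, for any $v$ and any $f\in K_v[x]$ near $x^r$, the polynomial $w_f$ has a monic factor $g\in K_v[x]$ of degree $r$ near $x^r$. Then $f$ is proportional to $f_g$. In particular the map $g\mapsto[f_g]\in\bP^r$ is dominant, so $f_g$ is general when $g$ is. Scaling $f$ does not affect (G3). We will impose non-empty open conditions on $g$ at finitely many primes and then choose $g$ by weak approximation.

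\emph{Step 3: the primes $v\in T\sm\{v_0\}$.} Take $f\in K_v[x]$ monic, with roots that are distinct non-zero squares in $K_v$ very close to $0$. The roots $\xi$ of $f_1$ are simple and lie in $\Omega_v(\psi)$, and all values $m_1(\xi)$ lie in the square class of $m(0)$. For small $\varepsilon\in K_v^*$, the fibre of $\phi$ over $m(0)/\varepsilon^2$ is given by
\[ f_1(x)=\pm\varepsilon\sqrt{m_1(x)/m(0)} . \]
It has two points of $K_v$ near each $\xi$, and these exhaust the fibre. So $\Omega_v(\phi\psi)\ne\emptyset$. This persists for nearby $f$, and by Step 2 it holds on a non-empty open set of $g$.

\emph{Step 4: the primes $v\notin T$.} Call $v$ \emph{exceptional} if $d$ is odd and $0$ meets $B_\psi$ at $v$. There are finitely many such primes. At each of them we require that $g$ be integral and $f_g(0)$ a unit. To see that this is possible, note that $f\mapsto w_f$ is injective modulo $v$. Indeed, otherwise some $x\bar m/\bar f^2$ would have derivative zero. It would be constant, as its degree is less than the characteristic, whereas $x\bar m$ has a simple zero. Hence $w_x,\dots,w_{x^r}$ are linearly independent as functions on the residue field, and $\det(w_{x^j}(z_i))_{1\le i,j\le r}$ is a unit for suitable $z_i\in\cO_v$. For $g=\prod(x-z_i)$, this determinant is $\pm f_g(0)$ times a Vandermonde determinant. So $f_g(0)$ is a unit.

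Now let $v\notin T$ be arbitrary, and scale $f$ to be primitive at $v$. The polynomial $\bar m_1$ is squarefree, except for a possible double zero at $0$ when $v$ is exceptional, and in that case $\bar f_1(0)\ne0$. So $\Delta=\gcd(\bar m_1,\bar f_1^2)$ is squarefree, and its zeros are simple zeros of $\bar m_1$. The reduction $\bar\phi$ is non-constant because $\bar m_1$ has a simple zero, and it is separable because its degree is small. Choose $t\in\cO_v^*$ whose reduction is neither a branch value of $\bar\phi$, nor its value at a zero of $\Delta$ or at the reduction of a point of $B_\psi$. The binary form $m_1-tf_1^2$ then has squarefree reduction, namely $\Delta$ times an equation for $\bar\phi^{-1}(\bar t)$. So $\phi^{-1}(t)$ consists of distinct points $\xi\in\bP^1(K_v^{\nr})$.

If $\xi$ does not reduce to a zero of $\Delta$, it does not meet $B_\psi$. If it reduces to a zero of $\Delta$ and meets a root $\beta$ of $m$, then
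\[ v(\xi-\beta)=v(m_1(\xi))=2v(f_1(\xi)) \]
is even, and it is finite as $f_1(\beta)\ne0$. In the remaining case $d$ is odd, $\xi$ meets $0$, and $v$ is not exceptional, so again $\xi$ does not meet $B_\psi$. Lemma \ref{lm:spec} now shows that $t\in\Omega_v(\phi\psi)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:skolem}]
Fix a finite prime $v_0\in S\sm R$. We may assume that $Y$ is affine of positive dimension.

\emph{Reduction to curves.} Theorem \ref{thm:MB} gives a closed point $D_1$ that is admissible outside a finite set $T'\supseteq T\cup\{v_0\}$. Applied to $T'$, it gives a closed point $D_2$ admissible at $T'\sm\{v_0\}$. By Bertini's theorem with base points \cite{AK}, there is a smooth geometrically irreducible closed curve $U\subseteq Y$ through $D_1$ and $D_2$. It meets $\Omega_v$ for all $v\ne v_0$. So the datum restricts to a Skolem datum on $U$, if we choose it arbitrarily at $v_0$.

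Take $\psi$ as in Theorem \ref{thm:belyi}, with a coordinate for which $P_\psi=\infty$. Write $B_\psi\subseteq\{\infty,b_1,\dots,b_l\}$ with distinct $b_i\in K$ and $l\ge1$. To apply Theorem \ref{thm:units} we must remove an obstruction in the finite group $A=C_K/H_S$, which we write additively.

\emph{Making the obstruction even.} Choose $T\supseteq S_\infty\cup\{v_0\}$ so large that for $v\notin T$, Lemma \ref{lm:spec} applies to $\psi$, the $b_i$ are integral, $\cO_v^*\subseteq H_S$, and the residue field has odd order greater than $2l+1$. By strong approximation choose $z\in\cO_{K,T}$ lying in $\Omega_v(\psi)$ for $v\in T\sm\{v_0\}$, such that $e_0=0$ and the $e_i=(b_i-z)^2$ are all distinct. The map $\psi'=(\psi-z)^2$ satisfies (G1) and (G2), and $B_{\psi'}\subseteq\{\infty,e_0,\dots,e_l\}$.

For $v\in T$ choose $\lambda_v\in K_v^*$ so small that all $(z\pm\lambda_v-b_i)/(z-b_i)$ lie in $K_v^*\cap H_S$ and, if $v\ne v_0$, that $z\pm\lambda_v\in\Omega_v(\psi)$. For $v\notin T$ choose a unit $\lambda_v$ such that all $z\pm\lambda_v-b_i$ are units. Then $t_v=\lambda_v^2$ lies in $\Omega_v(\psi')$ for all $v\ne v_0$, and
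\[ t_v-e_0=\lambda_v^2,\qquad t_v-e_i=-(z+\lambda_v-b_i)(z-\lambda_v-b_i)\quad(i\ge1). \]
The two factors on the right define id\`eles with the same class in $A$, and $-1$ is a principal id\`ele. So for each $i\ge0$ the class of $(t_v-e_i)_v$ has the form $2a_i$ with $a_i\in A$.

\emph{Removing the obstruction.} By Chebotarev's theorem there are distinct primes $v_0',\dots,v_l'\notin T$ such that a uniformizer $\varpi_i$ at $v_i'$ has class $-a_i$. We choose them among the primes at which Lemma \ref{lm:spec} applies to $\psi'$ and the $e_j$ do not meet. Replace $t_{v_i'}$ by $e_i+\varpi_i^2$. By Lemma \ref{lm:spec} this point lies in $\Omega_{v_i'}(\psi')$. Now all id\`eles $(t_v-e_i)_v$ lie in $H_S$.

Enlarge $T$ so that it contains $R$, the $v_i'$ and the primes excluded by Lemma \ref{lm:spec} for $\psi'$, and satisfies the hypothesis of Theorem \ref{thm:units}. That theorem gives $t\in K$ which lies in the open set $\Omega_v(\psi')$ for $v\in T\sm\{v_0\}$, and which does not meet $B_{\psi'}$ at any $v\notin S\cup T$. By Lemma \ref{lm:spec}, $t\in\Omega_v(\psi')$ at the latter primes too. Any closed point of $\psi'^{-1}(t)$ proves the theorem.
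\end{proof}

\section{Arithmetic applications}\label{sec:appl}

We prove Theorem \ref{thm:appl}. Call $v$ \emph{constrained} if $v\in R$ or $v\notin S$. Put $E_v=K_v$ in the first case and $E_v=K_v^{\nr}$ in the second. A closed point that is admissible at all constrained primes, for a datum with these fields, has residue field in $F=K_S^R$.

\subsection{Local extensions and the Hasse principle}

(A): Let $v\notin R$, and let $E/K_v$ be finite Galois, and unramified if $v\notin S$. Apply Theorem \ref{thm:skolem} to the affine line and the set $R\cup\{v\}$. At $v$, take the field $E$ and the open set of its primitive elements. We obtain a subfield of $F$ with completion $E$ at $v$. This proves (A).

In the same way we can make a given constrained prime split completely while prescribing a completion of large degree at some other prime of $S\sm R$. So every constrained prime has infinitely many extensions to $F$.

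(B): The variety comes from a variety $Y$ over a finite subextension $L$ of $F/K$. For constrained $v$, the Weil restriction satisfies
\[ (\Res_{L/K}Y)(E_v)=\prod_{\tau\colon L\to E_v}Y^\tau(E_v), \]
and this set is non-empty by hypothesis. So $\Res_{L/K}Y$ carries a Skolem datum with these fields $E_v$. Theorem \ref{thm:skolem} gives an $F$-point of $\Res_{L/K}Y$, and hence of $Y$. The same applies to every dense open subset of $Y$. \qed

\subsection{Riemann's existence theorem}

For constrained $v$ put $J_v=\Gal_{\overline K_v/E_v}$. Let $\cT_v$ be the profinite space of primes of $F$ over $v$. It is infinite and homogeneous, so it has no isolated points. Write $\Gal_F=\Gal_{\overline K/F}$. An embedding $\tau\colon\overline K\to\overline K_v$ induces $\tau^*\colon J_v\to\Gal_F$. Using a continuous section, choose embeddings $\tau_\fP$ that induce $\fP\in\cT_v$ and depend continuously on $\fP$. Put $\iota_\fP=\tau_\fP^*$. The images of the $\iota_\fP$ generate $\Gal_F$ as a closed normal subgroup.

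A \emph{family} in a finite group $B$ is a collection of homomorphisms $\beta_\fP\colon J_v\to B$, locally constant in $\fP\in\cT_v$ and trivial for almost all $v$. The free product $\Phi$ in (C) is the profinite group with maps $\iota_\fP\colon J_v\to\Phi$ that is universal for families (cf.\ \cite[Chapter IV, \S3]{NSW}). For $G=\Phi$ or $G=\Gal_F$, we say that $\rho\colon G\to B$ \emph{realizes} $\beta$ if $\rho\iota_\fP$ is conjugate to $\beta_\fP$ for every $\fP$.

\begin{lm}\label{lm:embed}
Let $G=\Phi$ or $G=\Gal_F$. Let $B\to A$ be a surjection of finite groups, and let $\beta$ be a family in $B$ whose images generate $B$ as a normal subgroup. Then every surjection $\alpha\colon G\to A$ realizing the image of $\beta$ lifts to a surjection $G\to B$ realizing $\beta$.
\end{lm}

\begin{proof}
Let $H$ be the kernel of $B\to A$. After conjugating $\beta$ by a locally constant function, we may assume that $\beta_\fP$ lifts $\alpha\iota_\fP$.

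Let $G=\Phi$. Split each of the finitely many open and closed sets on which $\beta_\fP$ is constant and non-trivial into $\sharp H$ non-empty open and closed pieces. On these pieces conjugate $\beta$ by the different elements of $H$. The resulting lift $\rho$ has image normalized by $H$, and $\rho(\Phi)H=B$. So $\rho(\Phi)$ is normal, and hence equal to $B$.

Let $G=\Gal_F$. Every embedding $\tau\colon\overline K\to\overline K_v$ has the form $\delta\tau_\fP\sigma$ with $\delta\in\Gal_{\overline K_v/K_v}$ and $\sigma\in\Gal_F$. Let $\tilde\sigma\in B$ lift $\alpha(\sigma)$, and let $\cC_\tau$ be the $H$-conjugacy class of
\[ j\longmapsto\tilde\sigma^{-1}\beta_\fP(\delta^{-1}j\delta)\,\tilde\sigma\qquad(j\in J_v). \]
This is a class of lifts of $\alpha\tau^*$. It is well defined because, by (A), $\delta$ is determined by $\tau$ up to $J_v$. It is locally constant in $\tau$, and equivariant for $\delta$ and $\sigma$. By compactness there is an open normal subgroup $G_0\subseteq\Gal_{\overline K/K}$ with $\cC_{\tau\sigma}=\cC_\tau$ for all $\sigma\in G_0$, all $\tau$ and all $v$. Shrinking $G_0$, we may assume that $\alpha$ extends to $\Gal_FG_0$ and is trivial on $G_0$. Let $L\subseteq F$ be the fixed field of $\Gal_FG_0$. The equivariance in $\sigma$ then holds for all of $\Gal_{\overline K/L}$.

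Embed $B$ in $\GL_m(\bZ)$, and let $Y$ be the twist of $\GL_m/H$ by $\alpha$. It is smooth and geometrically irreducible over $L$. A point $zH$ of $Y$ over an extension of $L$ gives the lift $\sigma\mapsto z^{-1}\sigma(z)$ of $\alpha$, up to $H$-conjugacy. By Hilbert's Theorem 90 every lift arises in this way. As $\GL_m\to\GL_m/H$ is \'etale, the class of the lift is locally constant on $Y^\tau(E_v)$, and for almost all $v$ it is trivial on integral points. So the points whose lift lies in $\cC_\tau$ form a non-empty open subset of $Y^\tau(E_v)$. By equivariance, this subset depends only on $\tau|_L$, and the product of these subsets is Galois-stable. For almost all constrained $v$ we shrink the product to the set of integral points. This gives a Skolem datum on $\Res_{L/K}Y$.

For each $h\in H$ choose a further finite prime, outside $R$ and with $\beta$ trivial above it, that splits completely in the fixed field of $G_0$. At this prime require that the point be $K_v$-rational, and that the lifts be unramified and send Frobenius to an $H$-conjugate of $h$. Theorem \ref{thm:skolem} gives a finite subextension $L'$ of $F/L$ and a lift $\rho\colon\Gal_{\overline K/L'}\to B$ of $\alpha$ whose restriction to $\Gal_F$ realizes $\beta$. The image of $\rho$ meets every conjugacy class of $H$, so it contains $H$ by Jordan's lemma. Hence $\rho$ is surjective. Thus $\rho(\Gal_F)$ is normal in $B$. It contains conjugates of the images of all $\beta_\fP$, so it equals $B$.
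\end{proof}

\begin{proof}[Proof of (C)]
We use Iwasawa's back-and-forth argument. Both groups are countably based. Suppose we have surjections $\Phi\to A$ and $\Gal_F\to A$ that realize the same family; we start with $A=1$. Refine one of them to a larger finite quotient $B$, and let $\beta$ be the family this quotient induces. Its images generate $B$ as a normal subgroup. By Lemma \ref{lm:embed} the other surjection lifts to a surjection onto $B$ realizing $\beta$. Alternating the two sides through cofinal sequences of finite quotients, we obtain an isomorphism $\Phi\to\Gal_F$. By compactness, it carries each $\iota_\fP$ of $\Phi$ to a conjugate of the $\iota_\fP$ of $\Gal_F$.
\end{proof}

\subsection{The $\mathrm K(\pi,1)$-property}

(D): Take $R=\emptyset$, so that $\tilde X=\Spec\cO_{F,S}$ is the universal covering of $\Spec\cO_{K,S}$. We must show that $\mathrm H^i(\tilde X,\bZ/p\bZ)=0$ for all primes $p$ and all $i\ge2$.

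Let $j\colon\Spec F\to\tilde X$ be the generic point. The groups $J_v$ are projective, so $\mathrm R^ij_*\bZ/p\bZ=0$ for $i\ge2$. The sheaf $\mathrm R^1j_*\bZ/p\bZ$ is supported on closed points, whose residue fields are algebraically closed by (A). So it has no higher cohomology, and its global sections are the families in $\bZ/p\bZ$. By (C), every such family comes from $\mathrm H^1(F,\bZ/p\bZ)$. Moreover $\Phi$ is projective, because a family can be lifted piece by piece along any surjection of finite groups. Hence $\mathrm H^i(F,\bZ/p\bZ)=0$ for $i\ge2$. The Leray spectral sequence of $j$ now gives the required vanishing. \qed

\end{document}
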